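\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corr}[lemma]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\title{Complex bounds and ergodicity for maps whose multipliers avoid the unit circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and statements of theorems}

Complex bounds say that high iterates of a map have bounded degree on small discs of definite shape near the critical orbits. Levin and van Strien \cite{LS} established them for real polynomials $z^\ell+c$, and deduced that the connected Julia sets in this family are locally connected. Off the real line such bounds are known only under combinatorial assumptions, and they can fail close to neutral cycles. We show that, for polynomials of any degree, a weak form of them holds whenever the multipliers keep away from the unit circle. We apply this to Lyubich's question \cite[Section 3]{Pb} on the ergodic components of Lebesgue measure on the Julia set.

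Say that a polynomial has \emph{gap} $\gamma>0$ if none of its cycles has a multiplier $\rho$ with $e^{-\gamma}<|\rho|<e^{\gamma}$. A set $A$ is \emph{invariant} if $f^{-1}(A)=A$. We shall prove the following.

\bigskip\noindent{\bf Main Theorem.}
{\em For each $d\ge2$ and $\gamma>0$ there is $N$ with the following property. If a polynomial of degree $d$ has gap $\gamma$, then its Julia set is, up to a set of zero area, the union of at most $N$ invariant sets on each of which Lebesgue measure is ergodic.}
\bigskip

In particular, every set of positive area in such a Julia set meets some grand orbit more than once, and almost all points of the Julia set have one of finitely many $\omega$-limit sets. Nothing is assumed about the critical points. There may be several of them, of any order, and they may be infinitely renormalizable of any type.

Julia sets of positive area were constructed by Buff and Ch\'eritat \cite{BC}, and among Feigenbaum polynomials by Avila and Lyubich \cite{AL2}. Lyubich \cite{Ly} showed that a rational map is ergodic on the sphere unless almost every orbit in the Julia set converges to the postcritical set; see also \cite[Chapter 3]{McM}. The difficulty is therefore the recurrence of critical points. To our knowledge, the earlier results which overcome it rely on growth of derivatives along critical orbits \cite{GS}, or on puzzles and a priori bounds, as in the work of Prado \cite{Pr} and of Avila and Lyubich \cite{AL1}. A priori bounds are available for real maps \cite{LS,CST} and for several classes of quadratic combinatorics \cite{Ka,DL,KKL}; the survey \cite{Du} describes what remains open.

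The Main Theorem comes from a result about all rational maps. We use the spherical metric, write $D(z,r)$ for discs, and write $J$ for the Julia set. Call a rational map $f$ \emph{$\eta$-discrete} if there is $r_0>0$ such that, whenever $r\le r_0$, $\dist(z,J)\le r_0$ and $k\ge1$, some point of $D(z,r)$ is moved by $f^k$ through a distance greater than $\eta r$. This is the analogue of a lower bound for the injectivity radius of a hyperbolic manifold.

\bigskip\noindent{\bf Theorem A.}
{\em The Julia set of an $\eta$-discrete rational map of degree $d\ge 2$ contains at most $N(d,\eta)$ disjoint invariant sets of positive area.}

\bigskip\noindent{\bf Theorem B.}
{\em A polynomial of degree $d$ with gap $\gamma$ is $\eta$-discrete, where $\eta>0$ depends only on $d$ and $\gamma$. Conversely, a polynomial which is $\eta$-discrete for some $\eta>0$ has a gap.}
\bigskip

To state the complex bounds behind Theorem A, fix a cycle $Z$ of period at least three and put
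$$P_t=Z\cup\{f^k(c)\,;\ c\text{ critical},\ 0\le k\le t\}.$$
A pair $(z,r)$ with $r>0$ is called a \emph{mark}. It is \emph{$M$-thick} for a set $P$ if $D(z,Mr)$ contains two points of $P$ at distance at least $r/M$. A family of marks $(z_j,r_j)$ is \emph{$M$-sparse} if, for each $(z,r)$, at most $M$ indices satisfy
\begin{equation}\label{box}
\dist(z_j,z)\le r,\qquad r\le r_j\le 2r .
\end{equation}
Let $x\in J$ lie outside the grand orbits of the critical points, and write $x_n=f^n(x)$. Let $r_n$ be the largest $r\le1$ such that the branch of $f^{-n}$ sending $x_n$ to $x$ is univalent on $D(x_n,r)$. The point $x$ is \emph{non-conical} if $r_n\to0$.

\bigskip\noindent{\bf Theorem C.}
{\em There is $M=M(d,\eta)$ as follows. Let $f$ be $\eta$-discrete of degree $d$, let $x$ be non-conical, and let $\delta>0$. For every sufficiently large $t$ there are a set $I$ of at least $t/5$ integers $j\ge t/4$, and radii $\sigma_j$, such that
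\begin{enumerate}
\item $f^j$ is at most $M$-valent on $D(x,\sigma_j)$, and the image has diameter less than $\delta$;
\item the marks $(x_j,\ell_j)$, where $j\in I$ and $\ell_j=\diam f^j(D(x,\sigma_j/2))$, are $M$-thick for $P_{2t}$ and form an $M$-sparse family.
\end{enumerate}}
\bigskip

Up to bounded ambiguity there are only $O(t)$ thick marks. So at every time scale, each non-conical point sees a definite fraction of the whole postcritical geometry with bounded degree.

It should be said plainly what is not proved here. Theorem C does not produce polynomial-like restrictions, and we obtain no local connectivity, either for Julia sets or for the Mandelbrot set. Maps with arbitrarily long saddle-node cascades, which are covered by \cite{LS}, are outside our hypothesis. Also, we do not show that $N$ can be taken to be the number of critical points.

Here is an outline of the proofs. The real bounds of \cite{LS} come from choosing the shortest among disjoint intervals. We use instead the fact that $f^t$ has only $O(t)$ critical values, together with a form of a counting lemma of Benjamini and Schramm \cite{BS}. We consider the last time at which a univalent disc around the orbit of $x$ is thick for $P_t$. After that time the disc either moves without being cut, or is carried along by a critical orbit. In both cases it passes through many different places. The passage from Theorem C to Theorem A is the density point argument of \cite{Ly}. Theorem B is a closing lemma in the spirit of J\o rgensen's inequality \cite{Jo}, and its last step is a Poincar\'e--Bendixson argument.

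Section 2 collects distortion estimates and Section 3 contains the counting lemma. Section 4 studies orbits which follow a critical orbit. Theorems C, A and B are proved in Sections 5, 6 and 7 respectively. The Main Theorem is the combination of Theorems A and B.

\section{Some notation and some background}

In Sections 4--6 all discs are small. We identify them with plane discs by means of a rotation of the sphere and a stereographic projection, and we write $|z-w|$ for the distance. The relation $a\asymp b$ means that $a/b$ is bounded above and below by positive constants depending only on $d$ and $\eta$. Besides the Koebe distortion theorem we need the following standard facts.

\medskip\noindent{\bf (F1)} If $D$ is a disc centred on $J$, then $f^m(D)\supset J$ for all large $m$. Hence the valence of $f^n$ on $D$ tends to infinity. Moreover, $\diam f^n(D)$ has a positive lower bound depending only on $f$ and the radius of $D$.

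\medskip\noindent{\bf (F2)} The holomorphic functions $h$ on the unit disc $\D$ which are at most $v$-valent and satisfy $h(0)=0$, $\diam h(\frac12\D)=1$ form a compact family. This is Cartwright's theorem; see \cite[Chapter 2]{Ha}. Consequently there is $c=c(v)>0$ such that, for every such $h$ and every $u\in\C$, some disc of radius $c$ in $\frac12\D$ is mapped univalently by $h$, with $c\le|h'|\le 1/c$ and $|h-u|\ge c$ on it.

\medskip\noindent{\bf (F3)} Let $W\subset\C$ be simply connected and let $g\colon W\to D(z,2s)$ be proper of degree at most $v$. If $g(w)\in D(z,s)$ and $\sigma=\dist(w,\partial W)$, then $\diam g(D(w,\sigma/2))$ is comparable to $s$, with constants depending only on $v$. Indeed, after composing with a Riemann map, $g$ belongs to a compact family of Blaschke products.

\medskip
The next lemma is familiar from proofs of Ma\~n\'e's theorem, such as \cite{ST}. It justifies the use of plane distortion estimates on the sphere.

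\begin{lemma}\label{small}
Given $f$, $H\ge0$, $\theta<1$ and $\varepsilon>0$, the following holds for all sufficiently small $s$. Let $w_0,\dots,w_n$ be an orbit in $J$ with $w_n\in D(z,\theta s)$. Suppose that at most $H$ of the pullbacks of $D(z,s)$ along $w_{n-1},\dots,w_0$ contain a critical point. Then all pullbacks of $D(z,\theta s)$ along this orbit are simply connected and have diameter less than $\varepsilon$.
\end{lemma}

\begin{proof}
A small disc misses one of two fixed cycles of period at least three, and then so do all its pullbacks. If $H=0$, the inverse branches, with $D(z,s)$ rescaled to unit size, therefore form a normal family of univalent maps. If a pullback of $D(z,\theta s)$ had diameter at least $\varepsilon$, the corresponding pullback of $D(z,s)$ would contain a disc of definite radius centred at some $w_i$. For small $s$ this contradicts (F1).

In general, choose $H$ equally spaced radii between $\theta s$ and $s$. Apply the same argument between consecutive critical passages, passing to the next smaller radius each time. A component of the preimage of a small simply connected domain is small and simply connected, and the degree stays at most $d^H$. So each pullback has bounded hyperbolic diameter in the next larger one, which is all that the argument needs.
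\end{proof}

\section{Counting marks near a finite set}

The following is a variant of \cite[Lemma 2.3]{BS}.

\begin{lemma}\label{count}
Let $P\subset\C$ be finite, let $(z_j,r_j)$ be an $M$-sparse family, and let $0<\beta<1$ and $m\ge1$. Consider the indices $j$ for which there are $u,v\in D(z_j,r_j/\beta)$ with $|u-v|\ge\beta r_j$, such that each of $D(u,\beta r_j/10)$ and $D(v,\beta r_j/10)$ contains at least $m$ points of $P$. The number of these indices is at most $C(\beta)M|P|/m$.
\end{lemma}

\begin{proof}
Fix finitely many dyadic grids such that every disc lies in a square of comparable size from one of them. Call a square \emph{heavy} if it contains at least $m/25$ points of $P$. Call it a \emph{fork} if at least two of its four children are heavy. Any $n$ forks of one grid give rise to at least $n$ disjoint heavy squares. So a grid has at most $25|P|/m$ forks.

Let $j$ be one of the indices in question. Choose a grid square $S\supset D(z_j,2r_j/\beta)$ of comparable size, and subdivide it into dyadic squares with side in $(\beta r_j/20,\beta r_j/10]$. Each of the two small discs meets at most $25$ of these squares, and no square meets both. So two distinct squares of the subdivision are heavy. Their smallest common ancestor is a fork inside $S$, of side at least $\beta r_j/20$. By sparseness, a given fork arises in this way from at most $C(\beta)M$ indices.
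\end{proof}

Taking $m=1$, and covering the sphere by two charts, we get:

\begin{corr}\label{thick}
An $M'$-sparse family of small marks which are $M$-thick for $P$ has at most $C(M)M'|P|$ members.
\end{corr}

\begin{corr}\label{limit}
Consider a sequence of $M$-sparse families $(z_j,r_j)_{j\in I}$ and of sets $P\subset\C$ with $|P|\le M|I|$, where $M$ is fixed. After passing to a subsequence, one can choose $j\in I$ so that the sets $(P-z_j)/r_j$ accumulate only on a closed countable subset of $\C$.
\end{corr}

\begin{proof}
For $\beta=2^{-i}$, $i\ge1$, choose $m=m_i$ so that the bound in Lemma~\ref{count} is at most $2^{-i-1}|I|$. Some $j$ is then counted for no $i$. Pass to a subsequence along which the rescaled sets converge in the Hausdorff sense on compact sets.

If their cardinalities are locally bounded, the limit is discrete. Otherwise we may assume that there is a point $u$ such that the number of rescaled points in every neighbourhood of $u$ tends to infinity. By the choice of $j$, the cardinalities are then locally bounded in $\C\setminus\{u\}$. So the limit is discrete away from $u$.
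\end{proof}

\section{Following a critical orbit}\label{follow}

Fix an $\eta$-discrete map $f$, with $\eta\le1$, and a non-conical point $x$. We use a large constant $L=L(d,\eta)$, and an integer $n_0$ so large that $Lr_n$ is very small for $n\ge n_0$. Here $o(1)$ denotes a quantity which becomes as small as we please when first $L$ and then $n_0$ are taken large, uniformly in all other data. A map is \emph{almost affine} on a disc if its derivative there is constant up to a factor $1+o(1)$.

Given $t$, call a time $n$ \emph{thick} if $(x_n,r)$ is $L$-thick for $P_t$ for some $r\le r_n$. Since $P_t$ is finite and $r_n\to0$, there are only finitely many thick times. Let $a$ be the last thick time which is at least $n_0$, and put $a=n_0$ if there is none.

For $n>a$ and $y\in P_t$ write
$$\varrho=|x_n-y|>0,\qquad \kappa(n,y)=\min\{1/10,\ r_n/\varrho\}.$$
We say that $n$ is \emph{attached} to $y$ if $\kappa(n,y)\ge1/40$. In that case $(x_n,\varrho/40)$ is not $L$-thick, and therefore
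\begin{equation}\label{ring}
\text{each }w\in P_t\text{ satisfies }\ |w-y|\le\varrho/\sqrt L\ \text{ or }\ |w-y|\ge\sqrt L\,\varrho .
\end{equation}
The points of the first kind form the \emph{cluster} of $(n,y)$. Note that the critical points belong to $P_t$.

\begin{lemma}\label{carry}
Let $n>a$, $\kappa(n,y)\ge1/15$ and $1\le p\le t$, and suppose that $y_i=f^i(y)\in P_t$ for $0\le i\le p$. Put $\varrho_i=|x_{n+i}-y_i|$ and $\kappa_i=\kappa(n+i,y_i)$. Then $n+i$ is attached to $y_i$ for each $i\le p$, and one of the following holds.
\begin{itemize}
\item[(a)] A branch of $f^{-p}$ is univalent on $D(y_p,\sqrt L\varrho_p)$, sends $y_p$ to $y$ and sends $x_{n+p}$ to $x_n$. Moreover $\kappa_p\ge(1-o(1))\kappa_0$.
\item[(b)] $f^p(D(y,\varrho_0/2))\subset D(y_p,\varrho_p/3)$, and $\kappa_p\ge1/10-o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Call $i$ \emph{critical} if the cluster of $(n+i,y_i)$ contains a critical point. We first show, by induction on $i$, that attachment and (a) hold up to and including the first critical index. For $i=0$ this is trivial.

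Suppose that they hold for $i$, and that $i<p$ is not critical. By \eqref{ring} there is no critical point within $\sqrt L\varrho_i$ of $y_i$, so $f$ is almost affine on $D(y_i,10\varrho_i)$. Hence $\kappa_{i+1}\ge\kappa_i/2\ge1/40$, and $n+i+1$ is attached to $y_{i+1}$. Also the required branch of $f^{-(i+1)}$ is univalent on $D(y_{i+1},2\varrho_{i+1})$. The critical values of $f^{i+1}$ lie in $P_t$. By \eqref{ring}, those in $D(y_{i+1},\sqrt L\varrho_{i+1})$ lie well inside the smaller disc. So the branch extends univalently to the larger disc.

By the Koebe theorem the whole branch is almost affine on $D(y_{i+1},10\varrho_{i+1})$. Comparing directly with time $n$ gives $\kappa_{i+1}\ge(1-o(1))\kappa_0$. Thus the errors do not accumulate along the orbit.

Now let $i<p$ be critical, with critical point $c$ of local degree $\nu\ge2$. Then $|c-y_i|=o(1)\varrho_i$, and $f(z)-f(c)=(1+o(1))\lambda(z-c)^\nu$ at this scale, for some $\lambda\ne0$. The pullback of $D(x_{n+i+1},\varrho_{i+1}/10)$ to $x_{n+i}$ is univalent. It lies within distance
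$$(1-0.9^{1/2}+o(1))\,\varrho_i<0.06\,\varrho_i$$
of $x_{n+i}$. Since $\kappa_i\ge1/15-o(1)$, we get $\kappa_{i+1}=1/10$, and the induction can be restarted at $i+1$.

Finally, follow the disc $D(y,\varrho_0/2)$ forwards, measuring its radius about $y_i$ in units of $\varrho_i$. A whole stretch without critical indices increases this radius by at most $o(1)$. A critical index replaces a radius $\theta\le1$ by at most $\theta^2+o(1)$. So (b) holds if there is a critical index $i<p$.
\end{proof}

\begin{lemma}\label{once}
Let $n>a$ and $\kappa(n,y)\ge1/12$. There are no critical point $c$ and integers $0\le k<k'\le t/2$ such that both $f^k(c)$ and $f^{k'}(c)$ belong to the cluster of $(n,y)$.
\end{lemma}

\begin{proof}
Suppose otherwise. Replace $y$ by $f^k(c)$, so that now $\kappa(n,y)\ge1/13$. Put
$$p=k'-k,\qquad y'=f^p(y),\qquad R_s=|x_{n+sp}-y|.$$
Then $|y-y'|=o(1)R_0$. By the pigeonhole principle there are $Q$ and $\tau\in(0,1/10)$, depending only on $\eta$, such that every $\lambda$ with $1-2\tau\le|\lambda|\le1+2\tau$ satisfies $|\lambda|^Q\le2$ and $|\lambda^q-1|\le\eta/2$ for some $1\le q\le Q$.

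We shall prove by induction that
\begin{equation}\label{grow}
R_{s+1}\ge(1+\tau)R_s,\qquad \kappa(n+(s+1)p,y)\ge1/14
\end{equation}
for all $s\ge0$. This is absurd, since it makes $r_{n+sp}$ unbounded.

Assume \eqref{grow} for the indices less than $s$, and apply Lemma~\ref{carry} at time $n+sp$. Write $R=R_s\ge R_0$ and $R'=|x_{n+(s+1)p}-y'|$. Suppose that $R'\le(1+2\tau)R$.

In case (b), $f^p$ maps $D(y,R/2)$ into a compact subset of itself. So there is an attracting periodic point within $2R$ of $J$. This is impossible for large $n_0$, because there are only finitely many attracting cycles.

In case (a), on $D(y,10R)$ we have
$$f^p(z)=y+\lambda(z-y)+o(1)R,\qquad |\lambda|=R'/R .$$
If $|\lambda|<1-2\tau$, we again obtain an attracting periodic point near $J$. Otherwise, for some $q\le Q$, the map $f^{pq}$ moves every point of $D(y,R)$ by less than $\eta R$. This contradicts discreteness.

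Hence $R'>(1+2\tau)R$. It follows that $R_{s+1}=(1+o(1))R'$, and the first inequality of \eqref{grow} holds.

For the second inequality, case (b) gives $\kappa(n+(s+1)p,y)\ge1/11$. In case (a), let $s_0\le s$ be minimal such that case (a) occurred at all the steps $s_0,\dots,s$. Then $\kappa(n+s_0p,y)\ge1/13$. The inverse branches at these steps all send $y'$ to $y$, so they are restrictions of the last one, which we call $g$.

On $\Delta=D(y,L^{1/4}R')$ the map $g$ is almost affine, with $|g'|\le1/(1+\tau)$. So $g$ maps $\Delta$ into itself and has a fixed point $w$ with $|w-y|=o(1)R_0$. The iterate $g^{s+1-s_0}$ is univalent on $\Delta$, and hence almost affine on $D(w,10R')$. It fixes $w$ and sends $x_{n+(s+1)p}$ to $x_{n+s_0p}$. Therefore
$$\kappa(n+(s+1)p,y)\ge(1-o(1))\,\kappa(n+s_0p,y)\ge1/14 .$$
This completes the induction.
\end{proof}

\section{The proof of Theorem C}

We keep the notation of Section~\ref{follow}. The constant $L$ is now fixed. The constant $M$ found below depends only on $d$ and $\eta$, so we may assume that $\delta$ is small in terms of $f$ and $M$. We take $n_0$ large in terms of $\delta$.

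If $a$ is thick, choose $r\le r_a$ such that $(x_a,r)$ is $L$-thick for $P_t$. Otherwise put $r=r_a$. We consider the integers $j\in[a+t/4,\,a+t/2]$. We shall show that, apart from a number of exceptions which is bounded independently of $t$, each of them has one of two types.

\begin{itemize}
\item[I.] The map $f^{j-a}$ has bounded valence on $D(x_a,c_0r)$, with image of diameter less than $\delta$. Here $c_0>0$ is an absolute constant.
\item[II.] For some $\sigma<r$, the map $f^{j-a}$ has bounded valence on $D(x_a,\sigma)$, with image of diameter less than $\delta$. The image of $D(x_a,\sigma/2)$ has diameter $\asymp s_j$, where $s_j$ is defined below.
\end{itemize}

\medskip\noindent{\em Step 1: times before the first cut.}
Let $b$ be the least $j>a$ for which the branch of $f^{-(j-a)}$ sending $x_j$ to $x_a$ is not univalent on $D(x_j,2r_j)$. Put $b=\infty$ if there is no such $j$.

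If $a<j<b$, the pullback of $D(x_j,3r_j/2)$ is not contained in $D(x_a,r_a)$, by the maximality of $r_j$. By the Koebe theorem it contains $D(x_a,c_0r_a)$. So $j$ has type I.

\medskip\noindent{\em Step 2: later times.}
Suppose that $b\le a+t/2$. The disc $D(x_b,2r_b)$ contains a critical value $y_b=f^k(c)$ with $1\le k\le b-a$, and $\kappa(b,y_b)=1/10$. For $b\le j\le a+t/2$ put
$$y_j=f^{k+j-b}(c).$$
These points have distinct indices, all at most $t/2$. Lemma~\ref{carry} gives $\kappa(j,y_j)\ge1/12$.

Let $s_j$ be the distance from $y_j$ to the nearest point of $P_t$ outside the cluster of $(j,y_j)$. By \eqref{ring} we have $s_j\ge\sqrt L\,|x_j-y_j|$. By Lemma~\ref{once},
\begin{equation}\label{sep}
|y_j-y_{j'}|\ge s_j\qquad\text{for }j'\ne j .
\end{equation}
So $s_j\le\delta$ for all but $O(\delta^{-2})$ values of $j$, and we discard the exceptions.

Pull back $D(y_j,s_j/2)$ along $x_j,\dots,x_a$. If the pullback at time $i<j$ contains a critical point $c'$, then $f^{j-i}(c')$ lies in the cluster of $(j,y_j)$. By Lemma~\ref{once}, this happens at most once for each $c'$. By Lemma~\ref{small}, the pullback $W$ of $D(y_j,s_j/4)$ at time $a$ is small and simply connected. It is mapped onto this disc with degree at most $d^{2d-2}$.

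Put $\sigma=\dist(x_a,\partial W)$. If $\sigma\ge r$, then $j$ has type I. Otherwise (F3) shows that $j$ has type II.

\medskip\noindent{\em Step 3: the source discs.}
In either type we have a disc $B\subset D(x_a,r_a)$, centred at $x_a$, on which $f^{j-a}$ has bounded valence. Pull it back univalently to $x$. By the Koebe theorem and (F2), the pullback contains a disc $D(x,\sigma_j)$ which satisfies the first assertion of Theorem C, with
$$\ell_j\asymp\diam f^{j-a}(\tfrac12B).$$
For large $t$ we have at least $t/5$ values of $j$. It remains to check thickness and sparseness, and this may be done for each type separately.

In type II we have $\ell_j\asymp s_j$ and $|x_j-y_j|\le s_j/8$. There are two points of $P_t$ at distance $s_j$, one of them being $y_j$. This gives thickness, and \eqref{sep} gives sparseness.

\medskip\noindent{\em Step 4: marks of type I are thick.}
If $a$ is not thick, then $a=n_0$ and $r$ does not depend on $t$. In that case (F1) shows that type I does not occur when $t$ is large. So assume that $a$ is thick.

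Let $\rho_t$ be the density of the hyperbolic metric on the complement of $P_t$. Compare this domain with the sphere punctured at a distant point of $Z$ and at the two points which witness thickness. This gives $\rho_t\ge c_1/r$ on $D(x_a,r)$, with $c_1=c_1(L)>0$.

The set $P_{2t}$ contains $f^{j-a}(P_t)$ and the critical values of $f^{j-a}$. The Schwarz lemma therefore gives
\begin{equation}\label{schwarz}
\rho_{2t}(f^{j-a}(z))\,|Df^{j-a}(z)|\ge\rho_t(z)\ge c_1/r
\end{equation}
for $z\in D(x_a,r)$, wherever the left side is defined.

Suppose that $(x_j,\ell_j)$ is not $M$-thick for $P_{2t}$. Then all points of $P_{2t}$ in $D(x_j,M\ell_j)$ lie within $\ell_j/M$ of a single point $u$. By (F2) there is $z\in D(x_a,c_0r/2)$ such that $|Df^{j-a}(z)|\asymp\ell_j/r$, and such that $w=f^{j-a}(z)$ is at distance at least $c_2\ell_j$ from $u$. Here $c_2>0$ depends only on $d$.

If $|u-x_j|\le\sqrt M\ell_j$, the annulus $\ell_j/M<|\zeta-u|<M\ell_j/2$ contains $w$ and misses $P_{2t}$. Otherwise the disc $D(x_j,\sqrt M\ell_j/2)$ has these properties. In both cases
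$$\rho_{2t}(w)\le \frac{C}{\ell_j\log M}.$$
For large $M$ this contradicts \eqref{schwarz}.

\medskip\noindent{\em Step 5: marks of type I are sparse.}
The maps $h_j=f^{j-a}|D(x_a,c_0r)$ of type I have a common domain and bounded valence. Suppose that many of their marks satisfy \eqref{box} for the same pair. After one common rescaling of the domain and one of the range, these maps lie in a fixed compact family of non-constant maps, by (F2).

If their number exceeds a constant depending on $d$ and $\eta$, then two of them, $h_j$ and $h_{j'}$ with $j<j'$, are as close as we wish. On a disc of definite rescaled radius, $h_j$ has an inverse branch, and there $f^{j'-j}=h_{j'}\circ h_j^{-1}$. This iterate moves the points of that disc by less than $\eta$ times its radius. The disc is small and close to $J$, so this contradicts discreteness. Theorem C follows. \qed

\section{The proof of Theorem A}

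Let $A_1,\dots,A_m\subset J$ be disjoint invariant sets of positive area. Choose a density point $x^i\in A_i$ outside the grand orbits of the critical points.

Suppose first that some $x^i$ is conical, that is, $r_n\not\to0$. Along a subsequence, a fixed small disc centred on $J$ is pulled back with bounded distortion to neighbourhoods of $x^i$. These neighbourhoods shrink, by (F1). So $A_i$ has full area in that disc, and hence in the sphere. Then $m=1$.

Otherwise apply Theorem C to all the points $x^i$ with the same large $t$. By (F1), the radii $\sigma_j$ tend to zero uniformly as $t\to\infty$. So the proportion of $D(x^i,\sigma_j)$ occupied by $A_i$ tends to one. By (F2), a disc of definite relative size in $D(x^i,\sigma_j/2)$ is mapped univalently by $f^j$, with derivative $\asymp\ell_j/\sigma_j$. Since $A_i$ is invariant,
$$\operatorname{area}\bigl(A_i\cap D(f^j(x^i),\ell_j)\bigr)\ge c\,\ell_j^2,\qquad c=c(d,\eta)>0 .$$

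Fix a pair $(z,r)$. If a mark belonging to $x^i$ satisfies \eqref{box}, then $A_i$ has area at least $cr^2$ in $D(z,3r)$. As the sets $A_i$ are disjoint, this can happen for at most $30/c$ values of $i$. So the union of the $m$ families of marks is $(30M/c)$-sparse, however large $m$ is. All its members are $M$-thick for $P_{2t}$. Corollary~\ref{thick} gives
$$mt/5\le C(d,\eta)\,\bigl((2d-2)(2t+1)+|Z|\bigr).$$
Letting $t\to\infty$ bounds $m$ in terms of $d$ and $\eta$. \qed

\section{The proof of Theorem B}

The converse assertion is elementary. If $f$ has no gap, then it has a neutral cycle or it has repelling cycles with $|\rho|\to1$. A Siegel disc gives iterates close to the identity on small discs near its boundary. In the other cases we have cycles in $J$ for which, by the pigeonhole principle, a power of $\rho$ is arbitrarily close to $1$. The corresponding iterate is close to the identity on a sufficiently small disc around a point of the cycle.

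For the direct assertion we use the Euclidean metric. On small discs near the Julia set of a polynomial it is almost proportional to the spherical one. If $\rho^n$ is close to $1$ for some $n\ge1$, then $|\rho|$ is close to $1$. So it suffices to prove the following.

\begin{prop}
Consider a sequence of polynomials $f$ of degree $d$. Suppose that an iterate of each moves all points of some disc by at most $\eta$ times its radius, where $\eta\to0$. Then, along a subsequence, an iterate of $f$ has a fixed point whose multiplier tends to $1$.
\end{prop}

\begin{proof}
We suppress the index of the sequence and pass to subsequences freely. In this proof $o(1)$ refers to this sequence.

After shrinking the disc and multiplying $\eta$ by a constant, we have an iterate $F=f^k$, $k\ge1$, such that
\begin{equation}\label{adm}
F\text{ is univalent on }D(z_0,2r),\qquad |F(z)-z|\le\eta r\ \text{ on }D(z_0,r).
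\end{equation}
For this disc and this $\eta$, take $k$ minimal with these properties. Let $\theta\ge2r$ be the largest radius such that $F$ is univalent on $D(z_0,\theta)$. Put
$$\varphi_i(\zeta)=f^i(z_0+\theta\zeta),\qquad \tilde F=\varphi_0^{-1}\circ F\circ\varphi_0 .$$
The maps $\varphi_0,\dots,\varphi_k$ are univalent on $\D$. We have $\tilde F(0)\to0$ and $\tilde F'(0)\to1$. So we may assume that $\tilde F$ converges on $\D$ to a map $\Phi$ with $\Phi(0)=0$ and $\Phi'(0)=1$.

If $\Phi\ne\id$, Hurwitz's theorem gives fixed points of $\tilde F$ tending to $0$. Their multipliers tend to $1$, and we are done. So assume that $\tilde F\to\id$. Consider the marks $(z_j,u_j)=(\varphi_j(0),|\varphi_j'(0)|)$, $0\le j<k$.

\medskip\noindent{\bf Case I.} {\em The marks are $M$-sparse for some fixed $M$.} We show that this cannot happen.

The map $F$ has at most $(d-1)k$ critical values. Choose $j$ by Corollary~\ref{limit}, and use the coordinate $(z-z_j)/u_j$. In this coordinate the critical values accumulate only on a closed countable set $\Sigma$. Since $F\circ\varphi_j=\varphi_j\circ\tilde F$, the map $F$ tends to the identity near $0$.

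Continue its local inverse along a fixed path in $\C\setminus\Sigma$. The continuations are univalent on the discs of a fixed chain covering the path. By the Koebe theorem and the identity theorem, they all tend to the identity. Two inverse branches which are both close to the identity on a disc coincide.

Now $\C\setminus\Sigma$ is connected and contains arbitrarily large circles centred at $0$. By the above, each such circle eventually lifts to a closed curve which is close to it and covers it once. Since $F$ is a polynomial, it maps the inside of this curve conformally onto the inside of the circle. By the maximum principle, $F\to\id$ on all compact subsets of $\C$ in our coordinate.

The factor $f^{k-j}$ of $F$ is then univalent on arbitrarily large discs in this coordinate. So it is asymptotically affine on bounded sets. It commutes with $F$ and sends $z_j$ to $z_0+o(\theta)$. Its derivative at $z_j$ has modulus $(1+o(1))\theta/u_j$. It follows that $\tilde F\to\id$ on all compact subsets of $\C$. So $F$ is eventually univalent on $D(z_0,2\theta)$, contrary to the choice of $\theta$.

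\medskip\noindent{\bf Case II.} {\em The number $M$ of marks satisfying \eqref{box} for a suitable pair tends to infinity.}

Divide $[0,k)$ into about $\sqrt M$ equal intervals. One of them contains at least a constant times $\sqrt M$ of these indices. After a common rescaling, the corresponding maps $\varphi_j$ lie in a compact family of univalent maps. So there are indices $j$ and $j+m$, with $1\le m=o(k)$, such that
$$\psi=\varphi_j^{-1}\circ\varphi_{j+m}\to\id$$
on compact subsets of $\D$. Put $G=f^m$. Applying $f^{k-j}$ to $G\circ\varphi_j=\varphi_j\circ\psi$, and using $\varphi_k=\varphi_0\circ\tilde F$, we find that
$$\tilde G=\varphi_0^{-1}\circ G\circ\varphi_0=\tilde F\circ\psi\circ\tilde F^{-1}\to\id$$
on compact subsets of $\D$. For all $i$ we have
\begin{equation}\label{conj}
G\circ\varphi_i=\varphi_{i+m}=\varphi_i\circ\tilde G,\qquad \varphi_{i+k}=\varphi_i\circ\tilde F .
\end{equation}

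The map $G$ is univalent on $D(z_0,2r)$, and $m<k$. By the minimality of $k$, it fails the second condition in \eqref{adm}. Hence there is $w$ with $|w|\le1/2$ such that
$$\alpha=\tilde G(w)-w\quad\text{and}\quad\alpha'=\tilde F(w)-w\quad\text{satisfy}\quad|\alpha'|<|\alpha|\to0 .$$
We close up the orbit of this point by spreading the error $\alpha'$ evenly along it. Put
$$w_i=w-\frac ik\,\alpha',\qquad y_i=\varphi_i(w_i)\qquad(0\le i<k),$$
and read the index of $y_i$ modulo $k$. We claim that, uniformly in $i$,
\begin{equation}\label{step}
y_{i+m}=\varphi_i\bigl(w_i+\alpha+o(\alpha)\bigr).
\end{equation}

To see this, note that $\tilde G'$ and $\tilde F'$ tend to $1$. So within distance $O(\alpha)$ of $w$, the maps $\tilde G$ and $\tilde F$ are translations by $\alpha$ and $\alpha'$, up to an error $o(\alpha)$. If $i+m<k$, then $w_{i+m}=w_i+o(\alpha)$, and \eqref{step} follows from \eqref{conj}. Otherwise put $i'=i+m-k<m$ and $w'=\tilde F^{-1}(w_{i'})$. Then
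$$w'=w-\alpha'+o(\alpha)=w_i+o(\alpha),\qquad y_{i'}=\varphi_{i'+k}(w')=\varphi_i(\tilde G(w')),$$
which again gives \eqref{step}.

Join $y_0,y_m,y_{2m},\dots$ by straight segments, each traversed in unit time. This gives a closed polygonal curve $z(s)$. By \eqref{conj}, \eqref{step} and the Koebe theorem, along this curve $G(z)\ne z$ and
$$\frac{dz}{ds}=(1+o(1))\,(G(z)-z),\qquad G'(z)=1+o(1).$$
In particular, consecutive edges point in almost the same direction. So the first self-intersection cuts out a Jordan curve $\Gamma=z([s_1,s_2])$, and
$$\int_\Gamma\frac{dz}{G(z)-z}=(1+o(1))(s_2-s_1)\ne0 .$$
Therefore $G$ has a fixed point inside $\Gamma$. Since $G'$ is a polynomial, the maximum principle shows that the multiplier of this fixed point is $1+o(1)$.
\end{proof}

This proves Theorem B, and with it the Main Theorem.

\begin{thebibliography}{KKL}
\bibitem[AL1]{AL1} A. Avila and M. Lyubich, {\em Hausdorff dimension and conformal measures of Feigenbaum Julia sets}, J. Amer. Math. Soc. {\bf 21} (2008), 305--363.
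\bibitem[AL2]{AL2} A. Avila and M. Lyubich, {\em Lebesgue measure of Feigenbaum Julia sets}, Ann. of Math. {\bf 195} (2022), 1--88.
\bibitem[BS]{BS} I. Benjamini and O. Schramm, {\em Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. {\bf 6} (2001), no. 23.
\bibitem[BC]{BC} X. Buff and A. Ch\'eritat, {\em Quadratic Julia sets with positive area}, Ann. of Math. {\bf 176} (2012), 673--746.
\bibitem[CST]{CST} T. Clark, S. van Strien and S. Trejo, {\em Complex bounds for real maps}, Comm. Math. Phys. {\bf 355} (2017), 1001--1119.
\bibitem[Du]{Du} D. Dudko, {\em On the MLC conjecture and the renormalization theory in complex dynamics}, arXiv:2512.24171.
\bibitem[DL]{DL} D. Dudko and M. Lyubich, {\em MLC at Feigenbaum points}, arXiv:2309.02107.
\bibitem[GS]{GS} J. Graczyk and S. Smirnov, {\em Non-uniform hyperbolicity in complex dynamics}, Invent. Math. {\bf 175} (2009), 335--415.
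\bibitem[Ha]{Ha} W. K. Hayman, {\em Multivalent functions}, second edition, Cambridge University Press, 1994.
\bibitem[Jo]{Jo} T. J\o rgensen, {\em On discrete groups of M\"obius transformations}, Amer. J. Math. {\bf 98} (1976), 739--749.
\bibitem[Ka]{Ka} J. Kahn, {\em A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics}, arXiv:math/0609045.
\bibitem[KKL]{KKL} J. Kahn, A. Kapiamba and M. Lyubich, {\em MLC for parabolically bounded primitive renormalization}, arXiv:2606.27272.
\bibitem[LS]{LS} G. Levin and S. van Strien, {\em Local connectivity of the Julia set of real polynomials}, Ann. of Math. {\bf 147} (1998), 471--541.
\bibitem[Ly]{Ly} M. Lyubich, {\em On typical behavior of the trajectories of a rational mapping of the sphere}, Soviet Math. Dokl. {\bf 27} (1983), 22--25.
\bibitem[McM]{McM} C. McMullen, {\em Complex dynamics and renormalization}, Princeton University Press, 1994.
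\bibitem[Pb]{Pb} B. Bielefeld and M. Lyubich (editors), {\em Problems in holomorphic dynamics}, Stony Brook IMS Preprint 1992/7, arXiv:math/9205209.
\bibitem[Pr]{Pr} E. Prado, {\em Ergodicity of conformal measures for unimodal polynomials}, Conform. Geom. Dyn. {\bf 2} (1998), 29--44.
\bibitem[ST]{ST} M. Shishikura and Tan Lei, {\em An alternative proof of Ma\~n\'e's theorem on non-expanding Julia sets}, in: The Mandelbrot set, theme and variations, Cambridge University Press, 2000, 265--279.
\end{thebibliography}

\end{document}
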